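\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{BL}{Hypothesis BL}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}\def\QQ{{\mathbb Q}}\def\RR{{\mathbb R}}\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}\def\PP{{\mathbb P}}\def\Aff{{\mathbb A}}
\def\bfa{{\mathbf a}}\def\bfb{{\mathbf b}}\def\bfc{{\mathbf c}}\def\bff{{\mathbf f}}
\def\bfg{{\mathbf g}}\def\bfh{{\mathbf h}}\def\bfk{{\mathbf k}}\def\bfm{{\mathbf m}}
\def\bfu{{\mathbf u}}\def\bfv{{\mathbf v}}\def\bfx{{\mathbf x}}\def\bfy{{\mathbf y}}
\def\bfz{{\mathbf z}}\def\bfF{{\mathbf F}}\def\bfN{{\mathbf N}}
\def\bfalp{{\boldsymbol\alpha}}\def\bfgam{{\boldsymbol\gamma}}
\def\bfxi{{\boldsymbol\xi}}\def\bflam{{\boldsymbol\lambda}}
\def\calB{{\mathcal B}}\def\calE{{\mathcal E}}\def\calH{{\mathcal H}}
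\def\calM{{\mathcal M}}\def\calN{{\mathcal N}}\def\calV{{\mathcal V}}
\def\calX{{\mathcal X}}\def\calZ{{\mathcal Z}}
\def\grC{{\mathfrak C}}\def\grJ{{\mathfrak J}}\def\grS{{\mathfrak S}}
\def\grM{{\mathfrak M}}\def\grm{{\mathfrak m}}
\def\dd{\,{\rm d}}
\def\le{\leqslant}\def\ge{\geqslant}

\begin{document}
\title[Prime values of polynomials]{The Bombieri--Lang conjecture and prime values of polynomials: quadratically many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11N32, 11P55, 11D72, 14G05}
\keywords{Bateman--Horn conjecture, forms in many variables, circle method.}

\begin{abstract}
Assume the weak Bombieri--Lang conjecture over $\QQ$, of which a proof has recently been announced. We prove the Bateman--Horn conjecture for every polynomial of degree $d$ in at least $3d(d+1)$ variables with non-singular leading form, together with a version for systems. In the same range, and under the same assumption, we show that almost all locally represented integers are represented, and that equations $F(\bfx)=G(\bfy)$ obey the Hasse principle. The proofs rest on a large values estimate for the Fourier coefficients that count restrictions of a polynomial to lines.
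\end{abstract}
\maketitle

\section{Introduction}
The conjecture of Bateman and Horn \cite{BH} predicts how often polynomials with integer coefficients take prime values. For non-linear polynomials in few variables, progress has depended on special algebraic structure \cite{FI,HB1} or on an average over the coefficients \cite{SS}. For a given polynomial without such structure one turns to the circle method, and here the number of variables required has been exponential in the degree. The cause is Weyl differencing, which doubles the requirement each time that it lowers the degree. In this paper we replace differencing by a single shift along a line, combined with a bound for the number of lines on which the polynomial has a prescribed restriction. Quadratically many variables then suffice. We derive the bound in question from the following statement.

\begin{BL}
The rational points of a geometrically irreducible variety over $\QQ$, of general type and positive dimension, are not Zariski dense.
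\end{BL}

This is the weak Bombieri--Lang conjecture over $\QQ$. Huang and Yu \cite[\S1]{HY} report that Davidson and Wooley \cite[Theorem 1.1]{DW} now state it as a theorem, deduced from a recent preprint. We know this development only through \cite{HY} and have not examined the proof. We therefore keep Hypothesis BL as an explicit assumption in all of our theorems, which become unconditional if the announced proof is correct. No other unproved statement is used.

Let $f_1,\ldots,f_r\in\ZZ[x_1,\ldots,x_n]$ have degrees $d_i\ge2$ and leading forms $F_i$. The {\em rank} of a form $G$ is the codimension in $\CC^n$ of the locus $\nabla G={\mathbf 0}$. Let $\kappa$ be the least rank of a non-trivial complex linear combination of forms $F_i$ that share a common degree. Thus $\kappa=n$ for a single polynomial with non-singular leading form. When $r=1$, the work of Birch \cite{Bi} applies for $\kappa>(d-1)2^d$, and Destagnol and Sofos \cite{DS} proved the Bateman--Horn conjecture for $d\ge3$ and $\kappa>(d-1)2^{d-1}$. Birch's bound has been refined \cite{BP,DiW}, but all published bounds over $\ZZ$ known to us remain exponential in $d$. Over function fields, where other tools are available, Hase-Liu \cite{HL} has reached quadratically many variables in Birch's theorem. The condition that we impose is
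\begin{equation}\label{1.1}
\kappa\ge(r+2)\sum_{i=1}^rd_i(d_i+1).
\end{equation}
For one polynomial this reads $\kappa\ge3d(d+1)$, which is weaker than the condition of \cite{DS} for every $d\ge6$.

We call $\bfxi\in\RR^n$ {\em regular} when the vectors $\nabla F_i(\bfxi)$ are linearly independent. Write $\omega_p$ for the proportion of the classes $\bfx$ modulo $p$ for which $p\mid f_1(\bfx)\cdots f_r(\bfx)$, and put
$$\grC=\prod_p(1-1/p)^{-r}(1-\omega_p).$$

\begin{theorem}\label{thm1}
Assume Hypothesis BL and \eqref{1.1}. Let $\calB\subset\RR^n$ be a compact box of regular points on which every $F_i$ is positive. Then $\grC$ converges absolutely, and the number of $\bfx\in P\calB\cap\ZZ^n$ for which $f_1(\bfx),\ldots,f_r(\bfx)$ are all prime is
$$\Bigl(\frac{\grC\,{\rm vol}(\calB)}{d_1\cdots d_r}+o(1)\Bigr)\frac{P^n}{(\log P)^r}.$$
Moreover, the sum of $\mu(f_1(\bfx))\cdots\mu(f_r(\bfx))$ over $\bfx\in P\calB\cap\ZZ^n$ is $o(P^n)$.
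\end{theorem}

When $r=1$, regularity follows from positivity by Euler's identity. In general the regular points are dense, by Lemma \ref{lem3.1} below. Hence the $f_i$ are simultaneously prime infinitely often, provided that their product has no fixed prime divisor and their leading forms are all positive at some real point.

We deduce Theorem \ref{thm1} from an asymptotic formula that holds in mean. By a {\em weight} we understand a smooth function $w:\RR^n\to[0,\infty)$ whose support is a compact set of regular points. For $\bfm\in\ZZ^r$, let
$$\varrho(\bfm)=\sum_{\bff(\bfx)=\bfm}w(\bfx/P).$$
Put
$$S(q,\bfa)=q^{-n}\sum_{\bfx\bmod q}e(\bfa\cdot\bff(\bfx)/q),\qquad I(\bfgam)=\int_{\RR^n}w(\bfxi)e(\bfgam\cdot\bfF(\bfxi))\dd\bfxi,$$
and define the singular series and singular integral by
$$\grS(\bfm)=\sum_{q=1}^\infty\sum_{\substack{\bfa\bmod q\\(q,\bfa)=1}}S(q,\bfa)e(-\bfa\cdot\bfm/q),\qquad \grJ(\bfu)=\int_{\RR^r}I(\bfgam)e(-\bfgam\cdot\bfu)\dd\bfgam.$$
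Throughout, we write
$$N_i=P^{d_i},\qquad R=\sum_{i=1}^rd_i,\qquad D=\tfrac12\sum_{i=1}^rd_i(d_i+1),\qquad K=2r+3,$$
and $\bfm/\bfN=(m_1/N_1,\ldots,m_r/N_r)$. In this notation, \eqref{1.1} asserts that $\kappa\ge(K+1)D$.

\begin{theorem}\label{thm2}
Assume Hypothesis BL and \eqref{1.1}. Then $\grS$ and $\grJ$ converge absolutely, and for every weight $w$ one has
$$\sum_{\bfm\in\ZZ^r}\bigl|\varrho(\bfm)-\grS(\bfm)\grJ(\bfm/\bfN)P^{n-R}\bigr|\ll P^{n-1/K^2}.$$
\end{theorem}

For a single polynomial the saving is $P^{1/25}$, whatever the degree. The average over $\bfm$ is essential to our method, and we do not obtain the Hasse principle for an arbitrary hypersurface. Two local-to-global principles do follow, however.

\begin{theorem}\label{thm3}
Assume Hypothesis BL, and let $d\ge2$.
\begin{enumerate}
\item[(a)] Let $f$ be an integral polynomial of degree $d$ whose leading form has rank at least $3d(d+1)$ and takes a positive value. Then the natural numbers represented by $f$ over every ring $\ZZ_p$, but not over $\ZZ$, have density zero.
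\item[(b)] Let $F$ and $G$ be non-singular integral forms of degree $d$ in $n_1$ and $n_2$ variables, where $n_1,n_2\ge3d(d+1)$. If $F(\bfx)=G(\bfy)$ has a non-trivial solution in every completion of $\QQ$, then it has $\gg P^{n_1+n_2-d}$ integral solutions with $|\bfx|,|\bfy|\le P$.
\end{enumerate}
\end{theorem}

To describe the proof of Theorem \ref{thm2}, fix $\bfy\in\ZZ^n$ and expand
\begin{equation}\label{1.2}
f_i(\bfx+t\bfy)=F_i(\bfy)t^{d_i}+\sum_{0\le j<d_i}c_{ij}(\bfx)t^j.
\end{equation}
The vector $\bfc=(c_{ij})$ consists of $R$ integral polynomials, and $c_{ij}$ has degree at most $d_i-j$. Given a constant $A\ge1$, consider the Fourier coefficients
$$\nu(\bfh)=\int_{[0,1)^R}\sum_{|\bfx|\le AP}e\bigl(\bfalp\cdot(\bfc(\bfx)-\bfh)\bigr)\dd\bfalp\qquad(\bfh\in\ZZ^R).$$
These count the points $\bfx$ with $|\bfx|\le AP$ and $\bfc(\bfx)=\bfh$. There are $O(P^D)$ relevant vectors $\bfh$, so one expects $\nu(\bfh)$ to have order $P^{n-D}$. We show that the coefficients appreciably larger than this carry little mass.

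\begin{theorem}\label{thm4}
Assume Hypothesis BL and \eqref{1.1}. Then one may choose $\bfy\in\ZZ^n$ so that, for each $A\ge1$, there is a number $C>0$ for which
$$\sum_{\nu(\bfh)>CP^{n-D+2/K}}\nu(\bfh)\ll P^{n-1}.$$
\end{theorem}

Once the large coefficients are removed, an average over $\bfx$ may be replaced, at small cost, by an average over all polynomials in $t$ of the shape \eqref{1.2}. Their constant and linear terms vary freely, and Parseval's identity then disposes of the minor arcs.

Several ideas come from elsewhere. Davidson and Wooley \cite{DW} use Hypothesis BL to bound the number of representations by a diagonal form away from a fixed hypersurface (see \cite[Theorem C]{HY}), and Theorem \ref{thm4} is a statement of the same kind for the non-diagonal system $\bfc$. The passage from non-density to uniform bounds through fibre powers is due to Caporaso, Harris and Mazur \cite{CHM}, and was carried to higher dimensions by Abramovich and Voloch \cite{AV}. We prove the version that we need in \S2. Shifting the variable and enlarging the set of coefficients is in the spirit of Vinogradov's method. Finally, our treatment of the minor arcs encodes the signs of the errors in an exponential sum, a device that goes back to \cite{BKW} and is applied to large Fourier coefficients in \cite[\S3]{BW}.

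We write $e(z)=e^{2\pi iz}$, and use $|\bfx|$ for the maximum norm and $\|\theta\|$ for the distance from $\theta$ to the nearest integer. The parameter $P$ is large and $p$ is prime. Implicit constants may depend on $\bff$, $w$, $\bfy$ and $A$. A variety is a reduced separated scheme of finite type, over $\QQ$ unless we say otherwise. A geometrically irreducible variety is of general type when it has a smooth projective model with big canonical class.

\section{Rational points in families of general type}
We require three facts from algebraic geometry. The symbol $Y^M_T$ denotes the $M$-fold fibre power of $Y$ over $T$.

\smallskip
(i) If $Y\to T$ is a smooth projective family of complex varieties of general type and positive dimension, with $T$ irreducible, then for some $M$ there is a dominant rational map from $Y^M_T$ to a variety of general type and positive dimension. This is the fibred power theorem of Abramovich \cite{Ab1}.

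(ii) Every irreducible complex variety has a dominant rational map to a variety of general type, possibly a point, through which all other such maps factor. This is the Lang map \cite{Ab2}.

(iii) In characteristic zero, if the members of an irreducible family of subvarieties sweep out a dense subset of a variety of general type, then the general member is of general type. This standard fact follows by cutting down the base until the total space is generically finite over the given variety, and applying the easy addition formula for Kodaira dimension.

\begin{lemma}\label{lem2.1}
Assume Hypothesis BL. Let $Y\to T$ be a smooth surjective morphism of geometrically irreducible varieties with geometrically irreducible fibres, and suppose that the generic fibre is of general type and positive dimension. Then, for some $M$, the rational points of $Y^M_T$ are not Zariski dense.
\end{lemma}

\begin{proof}
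Over a dense open subset of $T$, the family is birational to a smooth projective family of varieties of general type. By (i), there is an $M$ for which the Lang map of $Y^M_T$ has a target $W$ of positive dimension. The Lang map is unique, so it is preserved by every automorphism of $\CC$, and is therefore defined over $\QQ$. Hypothesis BL places $W(\QQ)$ in a proper closed subset of $W$. Every rational point of $Y^M_T$ lies in the preimage of this set or in the locus of indeterminacy.
\end{proof}

\begin{lemma}\label{lem2.2}
Assume Hypothesis BL. Let $\pi:X\to B$ be a dominant morphism of geometrically irreducible varieties whose generic fibre is geometrically irreducible and of general type. Then there is a proper closed subset $Z\subset X$ such that each fibre of $\pi$ contains $O(1)$ points of $X(\QQ)\setminus Z$.
\end{lemma}

\begin{proof}
By a {\em family} we mean a morphism of varieties $Y\to T$, together with a morphism $\iota:Y\to X$ that maps each geometric fibre $Y_t$ injectively into a single fibre of $\pi$. We claim that for each family there is a proper closed subset $Z\subset X$ such that, uniformly for $t\in T(\QQ)$, only $O(1)$ points $y\in Y_t(\QQ)$ have $\iota(y)\notin Z$. The lemma is the case $Y=X$, $T=B$.

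Let $m$ be the largest dimension of a fibre. We use induction on $m$, and for given $m$ on $\dim Y$. When $m\le0$ the fibres have bounded cardinality, so suppose that $m\ge1$. We may treat the irreducible components of $Y$ separately, and so we assume that $Y$ is irreducible and dominates $T$. Proper closed subsets of $Y$ are covered by the inductive hypothesis. Hence we are free to replace $Y$ by a dense open subset. In particular we may suppose $Y$ to be geometrically irreducible, since otherwise its rational points are not dense.

Let $T'$ be a variety whose function field is the algebraic closure of $\QQ(T)$ in $\QQ(Y)$. After shrinking, the morphism factors as $Y\to T'\to T$, where the fibres of the second map have bounded cardinality. Thus we may replace $T$ by $T'$. Shrinking again, we arrange that $Y\to T$ is smooth and surjective with geometrically irreducible fibres. By the inductive hypothesis we may suppose that these have dimension $m$.

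If $\iota$ is not dominant, we take $Z$ to be the closure of its image. Otherwise, the fibres $Y_t$ are birational to subvarieties that sweep out a dense subset of the geometric generic fibre of $\pi$. By (iii), the generic fibre of $Y\to T$ is of general type. Lemma \ref{lem2.1} then provides an integer $M$ and a non-empty open set $O_M\subset Y^M_T$ with no rational point. For $j=M-1,\ldots,0$, let $O_j\subset Y^j_T$ be the image of $O_{j+1}$ under the projection that forgets the last coordinate, where $Y^0_T=T$. These projections are smooth, so each $O_j$ is open and non-empty. For $0\le j<M$, consider the family
\begin{equation}\label{2.1}
(O_j\times_TY)\setminus O_{j+1}\longrightarrow O_j,
\end{equation}
mapped to $X$ by $(u,y)\mapsto\iota(y)$. Each of its fibres is a proper closed subset of an irreducible fibre $Y_t$, and so has dimension less than $m$. The claim therefore holds for these $M$ families.

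The part of $Y$ above $T\setminus O_0$ is a proper closed subset, so it remains to treat $t\in O_0(\QQ)$. Let $j$ be the largest index for which $O_j$ has a rational point $u$ above $t$. Then $j<M$, and for every $y\in Y_t(\QQ)$ we have $(u,y)\notin O_{j+1}$. All these points $(u,y)$ lie in the fibre of \eqref{2.1} above $u$. The claim follows on taking for $Z$ the union of the finitely many closed sets already obtained.
\end{proof}

\section{Large values of Fourier coefficients}
We prove Theorem \ref{thm4} by applying Lemma \ref{lem2.2} to linear sections of $K$ copies of the system $\bfc$. The first step is to choose the direction $\bfy$. Let $C_{ij}(\bfx)=C_{ij}(\bfx,\bfy)$ be the coefficient of $t^j$ in $F_i(\bfx+t\bfy)$. This is the homogeneous part of $c_{ij}$ of degree $d_i-j$. Let $\calV_\bfy$ be the cone of points $\bfx\in\CC^n$ at which the $R$ gradients $\nabla C_{ij}(\bfx)$, with $0\le j<d_i$, are linearly dependent.

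\begin{lemma}\label{lem3.1}
The cone on which $\nabla F_1,\ldots,\nabla F_r$ are linearly dependent has codimension at least $\kappa-r+1$. Moreover, there exists $\bfy\in\ZZ^n$ for which $\calV_\bfy$ has codimension at least $\kappa-R+1$.
\end{lemma}

\begin{proof}
If an affine variety is defined by polynomials of degree at most $k$, where $k\ge1$, then its dimension is at most that of the cone defined by their homogeneous parts of degree $k$. One sees this by intersecting its projective closure with the hyperplane at infinity. Hence, for each $\bflam\ne{\mathbf 0}$, the locus $\sum\lambda_i\nabla F_i(\bfx)={\mathbf 0}$ has dimension at most $n-\kappa$. The first assertion follows on letting $\bflam$ vary over $\PP^{r-1}$.

Now fix $\bflam\in\CC^R\setminus\{{\mathbf 0}\}$, and consider the variety $W\subset\CC^{2n}$ defined by
$$\sum_{i,j}\lambda_{ij}\nabla_\bfx C_{ij}(\bfx,\bfy)={\mathbf 0}.$$
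The term with indices $i,j$ is homogeneous of degree $d_i-1$ in $(\bfx,\bfy)$. Let $\delta$ be the largest $d_i$ for which some $\lambda_{ij}$ is non-zero, and let $W'$ be the cone obtained by retaining only the terms with $d_i=\delta$. Then $\dim W\le\dim W'$. As in \cite{Bi}, we intersect with a diagonal. On the subspace $\bfy=\tau\bfx$, the equations of $W'$ become
$$\sum_{d_i=\delta}\Bigl(\sum_{j<\delta}\lambda_{ij}\binom{\delta-1}{j}\tau^j\Bigr)\nabla F_i(\bfx)={\mathbf 0}.$$
For a suitable $\tau\in\CC$ one of the inner sums is non-zero, and then the intersection has dimension at most $n-\kappa$. Every component of $W'$ contains the origin, so $\dim W'\le2n-\kappa$.

On letting $\bflam$ vary over $\PP^{R-1}$, we find that the pairs $(\bfx,\bfy)$ with $\bfx\in\calV_\bfy$ form a variety of dimension at most $2n-\kappa+R-1$. The second assertion thus holds for all $\bfy$ in a dense open subset of $\CC^n$, and this contains integral points.
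\end{proof}

We fix such a vector $\bfy$ for the rest of the paper, and put $s=KD-2$. Since $D\ge R+1$, it follows from \eqref{1.1} that
\begin{equation}\label{3.1}
KR<s\le\kappa-R+1.
\end{equation}

\begin{lemma}\label{lem3.2}
There is an integral linear map $\ell:\Aff^{Kn}\to\Aff^{Kn-s}$ such that the morphism $\pi:\Aff^{Kn}\to\Aff^{KR+Kn-s}$ given by
$$\pi(\bfx_1,\ldots,\bfx_K)=\bigl(\bfc(\bfx_1),\ldots,\bfc(\bfx_K),\ell(\bfx_1,\ldots,\bfx_K)\bigr)$$
is dominant, and has a geometrically irreducible generic fibre of general type.
\end{lemma}

\begin{proof}
The Jacobian matrix of the $KR$ forms $C_{ij}(\bfx_k)$ has full rank unless some $\bfx_k$ lies in $\calV_\bfy$. By \eqref{3.1}, this exceptional cone has codimension at least $s$. A general linear subspace $\Lambda\subset\CC^{Kn}$ of dimension $s$ meets it only at the origin. By Bertini's theorem, the forms $C_{ij}(\bfx_k)$ then define a non-singular complete intersection of codimension $KR$ in $\PP(\Lambda)=\PP^{s-1}$. We may take $\Lambda$ to be rational, and we let $\ell$ have kernel $\Lambda$.

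Each geometric fibre of $\pi$ lies in a translate of $\Lambda$, where it is defined by equations $c_{ij}(\bfx_k)=h_{ijk}$. Homogenize these equations, in degree $d_i-j$, to obtain a subscheme $V$ of $\PP^s$. Its section by the hyperplane at infinity is the complete intersection just described. Hence $V$ has pure dimension $s-KR$, has no component at infinity, and is non-singular at its points at infinity. In particular $\pi$ is dominant. By generic smoothness, the affine part of $V$ is also non-singular for the generic fibre. In that case $V$ is a non-singular complete intersection of positive dimension, and so is irreducible. The degrees of its equations sum to $KD$. Its canonical sheaf is therefore ${\mathcal O}_V(KD-s-1)={\mathcal O}_V(1)$, which is ample.
\end{proof}

We can now prove Theorem \ref{thm4}. By Lemmas \ref{lem2.2} and \ref{lem3.2}, there is a non-zero polynomial $H(\bfx_1,\ldots,\bfx_K)$ such that each fibre of $\pi$ contains $O(1)$ integral points with $H\ne0$. Let $\calE\subset\ZZ^R$ be finite, and let $\calX$ be the set of $\bfx\in\ZZ^n$ with $|\bfx|\le AP$ and $\bfc(\bfx)\in\calE$. The map $\pi$ takes $O(|\calE|^KP^{Kn-s})$ values on $\calX^K$, and so the same bound holds for the number of points of $\calX^K$ with $H\ne0$.

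For a point of $\calX^K$ with $H=0$, let $k$ be the least index such that $H$ vanishes identically once $\bfx_1,\ldots,\bfx_k$ are substituted. Given $\bfx_1,\ldots,\bfx_{k-1}$, the point $\bfx_k$ is a zero of a non-zero polynomial of degree at most $\deg H$, and so there are $O(P^{n-1})$ choices for it. Altogether,
$$|\calX|^K\ll P^{n-1}|\calX|^{K-1}+|\calE|^KP^{Kn-s}.$$
Since $s/K=D-2/K$, there is a constant $C_0$, independent of $\calE$ and $P$, with
$$\sum_{\bfh\in\calE}\nu(\bfh)=|\calX|\le C_0P^{n-1}+C_0|\calE|P^{n-D+2/K}.$$
Take $\calE$ to be the set of $\bfh$ with $\nu(\bfh)>2C_0P^{n-D+2/K}$. The last term is then at most half of the left hand side, and Theorem \ref{thm4} follows with $C=2C_0$. Hypothesis BL enters the remaining sections only through this theorem.

\section{Preparations for the circle method}
We first show that the singular series and integral converge.

\begin{lemma}\label{lem4.1}
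Suppose that \eqref{1.1} holds. Then $S(q,\bfa)\ll q^{-r-3/2}$ whenever $(q,\bfa)=1$.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem and the divisor bound, it suffices to show that
\begin{equation}\label{4.1}
S(p^k,\bfa)\ll p^{-k(r+5/3)}
\end{equation}
when $(p,\bfa)=1$, uniformly in $p$ and $k$.

Suppose that $k=1$. We may take $p$ to be large. The statement that every non-trivial linear combination of forms $F_i$ of equal degree has rank at least $\kappa$ is a first-order statement, valid over $\CC$, and so it is valid over $\overline\FF_p$. Thus the leading form $G$ of $\bfa\cdot\bff$ modulo $p$ has rank at least $\kappa$. By Bertini's theorem, the restriction of $G$ to a general subspace of dimension $\kappa$ is non-singular. The discriminant of the restriction is therefore a non-zero polynomial of bounded degree in the coordinates of a basis, and so such a subspace exists over $\FF_p$. Deligne \cite[Th\'eor\`eme 8.4]{De} showed that if $g\in\FF_p[x_1,\ldots,x_\kappa]$ has degree $\delta$ prime to $p$ and non-singular leading form, then $|\sum e(g(\bfx)/p)|\le(\delta-1)^\kappa p^{\kappa/2}$. Applying this on each translate of our subspace gives $S(p,\bfa)\ll p^{-\kappa/2}$, which is stronger than \eqref{4.1}.

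Now let $k\ge2$, and put $l=\lfloor k/2\rfloor\ge k/3$. Substitute $\bfx=\bfu+p^{k-l}\bfv$ and sum over $\bfv$ modulo $p^l$. This shows that $|S(p^k,\bfa)|$ is at most the Haar measure of the set of $\bfu\in\ZZ_p^n$ with $\sum a_i\nabla f_i(\bfu)\equiv{\mathbf 0}\pmod{p^l}$. Some $a_i$ is a unit, so $p^l$ divides every $r\times r$ minor of the Jacobian matrix of $\bff$ at such a point. These minors have degree at most $\delta=R-r$, and their parts of degree $\delta$ are the corresponding minors for $\bfF$. By Lemma \ref{lem3.1}, the latter define a cone of codimension at least $t=\kappa-r+1$. Since $d(d+1)\ge6(d-1)$ for all integers $d$, we infer from \eqref{1.1} that $\kappa\ge6(r+2)\delta$. As $\delta\ge r$, it follows that $t/(2\delta)>3r+5$. Lemma \ref{lem8.1} of the appendix now bounds the measure by $O(p^{-(3r+5)l})$, and this gives \eqref{4.1}.
\end{proof}

Thus $\grS(\bfm)$ converges absolutely and is bounded, and the terms with $q>z$ contribute $O(z^{-1/2})$, uniformly in $\bfm$.

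Let $\bff_P(\bfxi)$ have components $N_i^{-1}f_i(P\bfxi)$, and define $I_P(\bfgam)$ like $I(\bfgam)$, but with $\bff_P$ in place of $\bfF$. The coefficients of $\bff_P-\bfF$ are $O(P^{-1})$. Since the support of $w$ is a compact set of regular points, the gradients of $\bfgam\cdot\bfF$ and $\bfgam\cdot\bff_P$ are $\gg|\bfgam|$ there. Repeated integration by parts gives
\begin{equation}\label{4.2}
|I(\bfgam)|+|I_P(\bfgam)|\ll_j(1+|\bfgam|)^{-j}\qquad(j\ge1).
\end{equation}
Also $I_P(\bfgam)-I(\bfgam)\ll|\bfgam|/P$. The geometric mean of these two bounds yields
\begin{equation}\label{4.3}
\int_{\RR^r}|I_P(\bfgam)-I(\bfgam)|\dd\bfgam\ll P^{-1/2}.
\end{equation}
By Fourier inversion, $\grJ$ is a smooth density for the image of the measure $w(\bfxi)\dd\bfxi$ under $\bfF$. It is supported in $\bfF({\rm supp}\,w)$ and has integral $\int w$. The implicit function theorem shows that $\grJ(\bfF(\bfxi))>0$ whenever $w(\bfxi)>0$.

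We use a smooth dissection, with the parameter
$$Q=P^{2(K+1)/K^2}.$$
Since $K=2r+3\ge5$, one has
\begin{equation}\label{4.4}
Q\le P^{12/25},\qquad Q^{r+1}=P^{1-1/K^2},\qquad P^{1/K}Q^{-1/2}=P^{-1/K^2}.
\end{equation}
Let $\varphi:\RR\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
$$\chi(\bfalp)=\sum_{q\le Q}\sum_{\substack{\bfa\in\ZZ^r\\(q,\bfa)=1}}\prod_{i=1}^r\varphi\bigl(N_iQ^{-1}(\alpha_i-a_i/q)\bigr).$$
This function has period $1$ in each variable. Distinct centres $\bfa/q$ differ by at least $Q^{-2}$ in some coordinate, and $4Q^3<P^2\le N_i$. Hence the summands have disjoint supports, and $0\le\chi\le1$. There are $O(Q^{r+1})$ centres modulo $\ZZ^r$, so the Fourier coefficients of $\chi$ satisfy
\begin{equation}\label{4.5}
\sum_{\bfk\in\ZZ^r}|\widehat\chi(\bfk)|\ll Q^{r+1}\prod_{i=1}^r\sum_{k\in\ZZ}\frac Q{N_i}\bigl|\widehat\varphi(kQ/N_i)\bigr|\ll Q^{r+1}.
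\end{equation}

Write
$$E(\bfalp)=\sum_{\bfx\in\ZZ^n}w(\bfx/P)e(\bfalp\cdot\bff(\bfx)).$$
By orthogonality we have $\varrho=\varrho_\grM+\varrho_\grm$, where
$$\varrho_\grM(\bfm)=\int_{[0,1)^r}\chi(\bfalp)E(\bfalp)e(-\bfalp\cdot\bfm)\dd\bfalp,$$
and $\varrho_\grm$ is defined in the same way with $1-\chi$ in place of $\chi$. We take $A$ so large that $|\bfxi|+|\bfy|\le A$ on the support of $w$, and so that $\varrho(\bfm)$ and $\grJ(\bfm/\bfN)$ both vanish outside the set
$$\calM=\{\bfm\in\ZZ^r:|m_i|\le AN_i\ (1\le i\le r)\}.$$
In \S5 we prove that
\begin{equation}\label{4.6}
\sum_{\bfm\in\calM}|\varrho_\grm(\bfm)|\ll P^{n-1/K^2},
\end{equation}
and in \S6 that, uniformly in $\bfm$,
\begin{equation}\label{4.7}
\varrho_\grM(\bfm)=\grS(\bfm)\grJ(\bfm/\bfN)P^{n-R}+O(P^{n-R}Q^{-1/2}).
\end{equation}
Since $|\calM|\ll P^R$, these two estimates and \eqref{4.4} imply Theorem \ref{thm2}.

\section{The minor arcs}
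For $\bfm\in\calM$, choose $\eta_\bfm$ of modulus $1$ with $\eta_\bfm\varrho_\grm(\bfm)=|\varrho_\grm(\bfm)|$. Put
$$\Theta(\bfalp)=\sum_{\bfm\in\calM}\eta_\bfm e(-\bfalp\cdot\bfm),\qquad
\psi(\bfz)=\int_{[0,1)^r}(1-\chi(\bfalp))\Theta(\bfalp)e(\bfalp\cdot\bfz)\dd\bfalp,$$
where $\bfz\in\ZZ^r$. Then
\begin{equation}\label{5.1}
\sum_{\bfm\in\calM}|\varrho_\grm(\bfm)|=\sum_{\bfx\in\ZZ^n}w(\bfx/P)\psi(\bff(\bfx)).
\end{equation}
By \eqref{4.5} and Parseval's identity,
\begin{equation}\label{5.2}
\psi(\bfz)\ll Q^{r+1}\qquad\text{and}\qquad\int_{[0,1)^r}|\Theta(\bfalp)|^2\dd\bfalp\ll P^R.
\end{equation}

Let $L=\lfloor P\rfloor$. For $\bfh=(h_{ij})\in\ZZ^R$ and $\theta\in\RR$, let $\bfg_\bfh(t)$ have the components $F_i(\bfy)t^{d_i}+\sum_{j<d_i}h_{ij}t^j$, and write
$$U_\theta(\bfh)=L^{-1}\sum_{t=1}^Le(\theta t)\psi(\bfg_\bfh(t)).$$
On the right hand side of \eqref{5.1}, replace $\bfx$ by $\bfx+t\bfy$ and average over $1\le t\le L$. Only points with $|\bfx|\le AP$ contribute, and we restrict the sum to these. Next, express $w((\bfx+t\bfy)/P)$ by Fourier inversion. Since $\widehat w$ is integrable, it follows from \eqref{1.2} that
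\begin{equation}\label{5.3}
\sum_{\bfm\in\calM}|\varrho_\grm(\bfm)|\ll\sup_\theta\sum_{|\bfx|\le AP}|U_\theta(\bfc(\bfx))|=\sup_\theta\sum_{\bfh\in\calH}\nu(\bfh)|U_\theta(\bfh)|.
\end{equation}
Here $\calH$ is the set of $\bfh\in\ZZ^R$ with $|h_{ij}|\le BP^{d_i-j}$, and $B\ge2$ is a constant large enough for $\calH$ to contain the support of $\nu$.

Put $X_i=2BP^{d_i-1}$, so that $X_i\ge4P$. Let $\calN(\bfalp)$ be the number of integers $u$ with $|u|<L$ and $\|u\alpha_i\|<1/X_i$ for $1\le i\le r$.

\begin{lemma}\label{lem5.1}
If $\chi(\bfalp)\ne1$, then $\calN(\bfalp)\le2P/Q+1$.
\end{lemma}

\begin{proof}
Let $u$ and $u'$ be positive integers counted by $\calN(\bfalp)$, and let $\bfb$ and $\bfb'$ be the integral vectors nearest to $u\bfalp$ and $u'\bfalp$. Then $|b_iu'-b_i'u|\le(u+u')/X_i<1$, so that $\bfb/u=\bfb'/u'$. Write this common value as $\bfa/q$ with $(q,\bfa)=1$. Every such $u$ is a multiple of $q$. If there are more than $P/Q$ of them, then the largest satisfies $qP/Q<u<P$. Hence $q<Q$ and
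$$|\alpha_i-a_i/q|<(uX_i)^{-1}<Q/N_i\qquad(1\le i\le r).$$
This forces $\chi(\bfalp)=1$.
\end{proof}

\begin{lemma}\label{lem5.2}
Uniformly in $\theta$, one has $\sum_{\bfh\in\calH}|U_\theta(\bfh)|^2\ll P^DQ^{-1}$.
\end{lemma}

\begin{proof}
Fix the coordinates $h_{ij}$ with $j\ge2$, for which there are $O(P^{D-2R+r})$ choices. Write $\bfh_0=(h_{i0})$ and $\bfh_1=(h_{i1})$. Then
$$U_\theta(\bfh)=\int_{[0,1)^r}(1-\chi(\bfalp))\Theta(\bfalp)V(\bfalp;\bfh_1)e(\bfalp\cdot\bfh_0)\dd\bfalp,$$
where
$$V(\bfalp;\bfh_1)=L^{-1}\sum_{t=1}^Le\bigl(t\bfalp\cdot\bfh_1+\vartheta(t,\bfalp)\bigr),$$
and the real number $\vartheta(t,\bfalp)$ does not depend on $\bfh_0$ or $\bfh_1$. Parseval's identity gives
\begin{equation}\label{5.4}
\sum_{\bfh_0\in\ZZ^r}|U_\theta(\bfh)|^2=\int_{[0,1)^r}(1-\chi(\bfalp))^2|\Theta(\bfalp)V(\bfalp;\bfh_1)|^2\dd\bfalp.
\end{equation}

To sum over $\bfh_1$, we use the non-negative kernel $\Upsilon(u)=(\sin(\pi u)/(\pi u))^2$, which is at least $4/\pi^2$ for $|u|\le\frac12$. When $X\ge2$, Poisson summation shows that
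$$\sum_{h\in\ZZ}\Upsilon(h/X)e(h\beta)=X\max\{0,1-X\|\beta\|\}.$$
Insert the factors $\Upsilon(h_{i1}/X_i)$, extend the sum to $\ZZ^r$ and open the square. This yields
$$\sum_{|h_{i1}|\le X_i/2}|V(\bfalp;\bfh_1)|^2\ll X_1\cdots X_rL^{-1}\calN(\bfalp).$$
By Lemma \ref{lem5.1}, the right hand side is $O(P^{R-r}Q^{-1})$ whenever $\chi(\bfalp)\ne1$. Hence, by \eqref{5.2}, the sum of \eqref{5.4} over $\bfh_1$ is $O(P^{2R-r}Q^{-1})$. Summing over the coordinates fixed at the outset completes the proof.
\end{proof}

We divide the final sum in \eqref{5.3} according to the size of $\nu(\bfh)$. By Theorem \ref{thm4} and \eqref{5.2}, the terms with $\nu(\bfh)>CP^{n-D+2/K}$ contribute $O(P^{n-1}Q^{r+1})$. For the remaining terms, the relation $\sum\nu(\bfh)\ll P^n$ gives $\sum\nu(\bfh)^2\ll P^{2n-D+2/K}$. By Cauchy's inequality and Lemma \ref{lem5.2}, they contribute $O(P^{n+1/K}Q^{-1/2})$. In view of \eqref{4.4}, both contributions are $O(P^{n-1/K^2})$, and this proves \eqref{4.6}.

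\section{The major arcs}
On the support of $\chi$ we may write $\alpha_i=a_i/q+\gamma_i/N_i$, with $q\le Q$, $(q,\bfa)=1$ and $|\bfgam|\le2Q$. Poisson summation in each residue class modulo $q$ gives
$$E(\bfalp)=\frac{P^n}{q^n}\sum_{\bfk\in\ZZ^n}\sum_{\bfz\bmod q}e\Bigl(\frac{\bfa\cdot\bff(\bfz)+\bfk\cdot\bfz}q\Bigr)\int_{\RR^n}w(\bfxi)e\Bigl(\bfgam\cdot\bff_P(\bfxi)-\frac{P\bfk\cdot\bfxi}q\Bigr)\dd\bfxi.$$
The derivatives of order $j$ of $w(\bfxi)e(\bfgam\cdot\bff_P(\bfxi))$ are $O_j(Q^j)$. When $\bfk\ne{\mathbf 0}$, integration by parts and \eqref{4.4} therefore bound the integral by
$$O_j\bigl((qQ/(P|\bfk|))^j\bigr)=O_j(P^{-j/25}|\bfk|^{-j}).$$
Taking $j$ large, we obtain
$$E(\bfalp)=P^nS(q,\bfa)I_P(\bfgam)+O(P^{n-R-1}).$$
Let $\grS(\bfm;Q)$ denote the part of the singular series with $q\le Q$. On integrating the last formula against $\chi(\bfalp)e(-\bfalp\cdot\bfm)$, we find that
$$P^{R-n}\varrho_\grM(\bfm)=\grS(\bfm;Q)\int_{\RR^r}I_P(\bfgam)e(-\bfgam\cdot\bfm/\bfN)\prod_{i=1}^r\varphi(\gamma_i/Q)\dd\bfgam+O(P^{-1}).$$
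By \eqref{4.2} and \eqref{4.3}, the integral is $\grJ(\bfm/\bfN)+O(P^{-1/2})$. By Lemma \ref{lem4.1}, we have $\grS(\bfm;Q)=\grS(\bfm)+O(Q^{-1/2})$. Since $\grS$ and $\grJ$ are bounded, \eqref{4.7} follows, and the proof of Theorem \ref{thm2} is complete.

\section{The arithmetic consequences}
For a natural number $W$, let $\grS_W(\bfm)$ be the part of the singular series with $q\mid W$. By orthogonality,
\begin{equation}\label{7.1}
\grS_W(\bfm)=W^{r-n}\,\#\{\bfx\bmod W:\bff(\bfx)\equiv\bfm\pmod W\}.
\end{equation}
Lemma \ref{lem4.1} shows that $\grS_p(\bfm)=1+O(p^{-3/2})$, and that $\grS(\bfm)=\grS_{z!}(\bfm)+O(z^{-1/2})$ for every natural number $z$.

\begin{proof}[Proof of Theorem \ref{thm1}]
By \eqref{7.1}, the mean of $\grS_W(\bfm)$ over the classes with $(m_1\cdots m_r,W)=1$ is
$$\grC_W=\prod_{p\mid W}(1-1/p)^{-r}(1-\omega_p).$$
Taking $W=p$, we see that each factor is $1+O(p^{-3/2})$, so $\grC$ converges absolutely.

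Let $w$ be a weight on whose support every $F_i$ is positive. Then $\grJ$ has compact support in $(0,\infty)^r$. Fix $z$ and put $W=z!$. The prime number theorem for arithmetic progressions gives
$$\sum_{m_1,\ldots,m_r\text{ prime}}\grS_W(\bfm)\grJ(\bfm/\bfN)=\Bigl(\grC_W\int w+o(1)\Bigr)\prod_{i=1}^r\frac{N_i}{\log N_i}.$$
Replacing $\grS_W$ by $\grS$ changes the left hand side by $O(z^{-1/2}P^R(\log P)^{-r})$. We apply Theorem \ref{thm2}, and let $P$ and then $z$ tend to infinity. This shows that
$$\sum_{m_1,\ldots,m_r\text{ prime}}\varrho(\bfm)=\Bigl(\frac{\grC}{d_1\cdots d_r}\int w+o(1)\Bigr)\frac{P^n}{(\log P)^r}.$$
The indicator function of $\calB$ lies between two such weights whose integrals are arbitrarily close, and the first assertion follows.

The sum of $\mu(m)$ over $m\le N$ in a fixed residue class is $o(N)$. The same argument therefore gives $\sum\mu(m_1)\cdots\mu(m_r)\varrho(\bfm)=o(P^n)$. Since $|\mu|\le1$, the second assertion follows by the same approximation of $\calB$.
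\end{proof}

For the proof of Theorem \ref{thm3} we take $r=1$. Then $\grS(m)=\prod_p\sigma_p(m)$, where $\sigma_p(m)=\lim_{k\to\infty}\grS_{p^k}(m)$. By Lemma \ref{lem4.1} the limit is uniform, so $\sigma_p$ is a non-negative continuous function on $\ZZ_p$. Also $\sigma_p(m)=1+O(p^{-3/2})$, and so there is a number $p_0$ with
\begin{equation}\label{7.2}
\grS(m)\ge\tfrac12\prod_{p\le p_0}\sigma_p(m)\qquad(m\in\ZZ).
\end{equation}
By \eqref{7.1} and Hensel's lemma, $\sigma_p(m)>0$ whenever $f(\bfx)=m$ has a solution in $\ZZ_p^n$ with $\nabla f(\bfx)\ne{\mathbf 0}$.

\begin{proof}[Proof of Theorem \ref{thm3}]
(a) In characteristic zero, a polynomial has only finitely many critical values. Hence the compact sets $\{m\in f(\ZZ_p^n):\sigma_p(m)\le\eta\}$ decrease to a finite set as $\eta\to0$, and their measures tend to zero. The upper density of the natural numbers in a compact subset of $\ZZ_p$ is at most its measure. Let $\varepsilon>0$. It follows from \eqref{7.2} that there is a number $\eta>0$ such that $\grS(m)\ge\eta$ for all locally represented $m$, apart from a set of upper density at most $\varepsilon$.

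The leading form $F$ takes all values in $[1,2]$ on a segment of some ray. Choose a weight that is positive on this segment, so that $\grJ\gg1$ on $[1,2]$. Put $N=P^d$. Each unrepresented $m\in(N,2N]$ with $\grS(m)\ge\eta$ contributes $\gg\eta P^{n-d}$ to the sum in Theorem \ref{thm2}. There are therefore $O(\eta^{-1}NP^{-1/25})$ such integers. Summing over dyadic intervals, we see that the exceptions have upper density at most $\varepsilon$. As $\varepsilon$ is arbitrary, this proves (a).

(b) The projective hypersurface $F(\bfx)=G(\bfy)$ is non-singular and geometrically irreducible. For each place $v$, its points over $\QQ_v$ are therefore Zariski dense. Hence there is a solution over $\QQ_v$ whose common value $m_v=F(\bfx)=G(\bfy)$ is non-zero, and for finite $v$ we scale it to be integral. Euler's identity shows that neither $\nabla F$ nor $\nabla G$ vanishes at this solution.

Thus the factors $\sigma_p$ belonging to $F$ and to $G$ are both bounded away from zero near $m_p$. By \eqref{7.2} and the Chinese remainder theorem, there is an arithmetic progression on which both singular series are $\gg1$. Choose weights positive at the two components of the real solution. Both singular integrals are then $\gg1$ on an interval about $m_\infty$. So there are $\gg P^d$ integers $m$ for which the two main terms are $\gg P^{n_1-d}$ and $\gg P^{n_2-d}$ respectively. By Theorem \ref{thm2}, all but $O(P^{d-1/25})$ of these have $\gg P^{n_1-d}$ representations by $F$ and $\gg P^{n_2-d}$ representations by $G$, in variables of size $O(P)$. Summing over $m$ and rescaling $P$ completes the proof.
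\end{proof}

\section{Appendix: a $p$-adic volume estimate}
It remains to prove the bound used in Lemma \ref{lem4.1}. For a single polynomial, sharper estimates for complete sums are due to Nguyen \cite{Ng}. The following lemma is enough for systems. Its proof compares two bounds for an interpolation determinant, as in the $p$-adic determinant method \cite{HB2}.

\begin{lemma}\label{lem8.1}
Let $\delta,t\ge1$. Let $g_1,\ldots,g_M\in\ZZ[x_1,\ldots,x_n]$ have degree at most $\delta$, and suppose that their homogeneous parts of degree $\delta$ define a cone of codimension at least $t$. Let $0<\lambda<t/(2\delta)$. Then the set of $\bfx\in\ZZ_p^n$ at which $p^l$ divides every $g_i(\bfx)$ has measure $O(p^{-\lambda l})$, uniformly in $p$ and $l\ge1$.
\end{lemma}

\begin{proof}
Some rational subspace of dimension $t$ meets the cone only at the origin. After a unimodular change of variables, it is spanned by the first $t$ coordinate vectors. We fix the other variables in $\ZZ_p$. The $g_i$ become polynomials over $\ZZ_p$ in $t$ variables. Their parts $G_i$ of degree $\delta$ are integral forms with no common non-trivial zero, and these do not depend on $p$ or on the values fixed. By Fubini's theorem, it suffices to bound the measure $V$ of the set $\calZ\subset\ZZ_p^t$ on which $p^l$ divides every $g_i$. We may suppose that $V>0$.

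Let $k$ be a large integer. In what follows, $\bfa$ and $\bfb$ run over the $J=\binom{k+t}t$ vectors of $t$ non-negative integers whose sum, denoted by $\deg\bfa$ or $\deg\bfb$, is at most $k$. Put
$$\Sigma=\sum_\bfa\deg\bfa=\frac{Jkt}{t+1}\ge\tfrac12Jk.$$
For points $\bfx_\bfb\in\calZ$, we consider the determinant $\Omega=\det(\bfx_\bfb^\bfa)$ of order $J$.

We first bound $|\Omega|_p$ from above. By the Nullstellensatz there are natural numbers $k_0\ge\delta$ and $\Delta$ such that, whenever $\deg\bfa\ge k_0$, one has $\Delta\bfx^\bfa=\sum u_iG_i$ with integral forms $u_i$ of degree $\deg\bfa-\delta$. Put $j(\bfa)=\max\{0,\lceil(\deg\bfa-k_0)/\delta\rceil\}$. By iteration, $\Delta^{j(\bfa)}\bfx^\bfa$ is a sum of products of $j(\bfa)$ of the forms $G_i$, each multiplied by an integral form of degree $\deg\bfa-j(\bfa)\delta$. Replace every $G_i$ by $g_i$. We obtain a polynomial over $\ZZ_p$ that differs from $\Delta^{j(\bfa)}\bfx^\bfa$ by terms of lower degree, and whose values on $\calZ$ are divisible by $p^{lj(\bfa)}$. These polynomials arise from the monomials by a triangular transformation. Hence
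\begin{equation}\label{8.1}
|\Omega|_p\le(\Delta p^{-l})^\Gamma,\quad\text{where}\quad\Gamma=\sum_\bfa j(\bfa)\ge\frac{\Sigma-k_0J}\delta\ge\Bigl(1-\frac{2k_0}k\Bigr)\frac\Sigma\delta.
\end{equation}

For a lower bound we choose the points at random. Give $\calZ$ the uniform distribution, and let $\phi_i(x_1,\ldots,x_i)$ be the conditional density of the $i$th coordinate given the earlier ones. Write $\tau_i$ for the expectation of $\log\phi_i$. The product of the $\phi_i$ equals $1/V$ on $\calZ$, so $\tau_1+\cdots+\tau_t=\log(1/V)$. For $i=1,\ldots,t$ in turn, choose elements $\xi_{a_1\ldots a_i}\in\ZZ_p$, independently given the earlier stages, with the densities $\phi_i(\xi_{a_1},\ldots,\xi_{a_1\ldots a_{i-1}},\,\cdot\,)$. Each point
$$\bfx_\bfa=(\xi_{a_1},\xi_{a_1a_2},\ldots,\xi_{a_1\ldots a_t})$$
is then uniformly distributed on $\calZ$. The polynomial
$$\Pi_\bfa(\bfx)=\prod_{i=1}^t\prod_{0\le j<a_i}(x_i-\xi_{a_1\ldots a_{i-1}j})$$
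differs from $\bfx^\bfa$ by terms of lower degree, and it vanishes at $\bfx_\bfb$ whenever $\bfb$ precedes $\bfa$ lexicographically. Consequently $\Omega=\pm\prod_\bfa\Pi_\bfa(\bfx_\bfa)$.

If $\xi$ has density $\phi$ on $\ZZ_p$ and $u\in\ZZ_p$ is fixed, then Jensen's inequality gives
$${\mathbb E}\log\bigl(|\xi-u|_p^{-1/2}/\phi(\xi)\bigr)\le\log\int_{\ZZ_p}|x|_p^{-1/2}\dd x=\log(1+p^{-1/2})\le\log2.$$
By conditional independence, each factor $\zeta=\xi_{a_1\ldots a_i}-\xi_{a_1\ldots a_{i-1}j}$ of $\Pi_\bfa(\bfx_\bfa)$ therefore satisfies ${\mathbb E}\log|\zeta|_p^{-1}\le2\tau_i+\log4$. Since $\sum_\bfa a_i=\Sigma/t$ for each $i$, we find that
$${\mathbb E}\log|\Omega|_p^{-1}\le(2\Sigma/t)\log(1/V)+\Sigma\log4.$$
For some choice of the points, then, $|\Omega|_p\ge4^{-\Sigma}V^{2\Sigma/t}$. Comparison with \eqref{8.1} gives
$$V\ll p^{-l(1-2k_0/k)t/(2\delta)},$$
with an implicit constant independent of $p$ and $l$. The lemma follows on taking $k$ large in terms of $\lambda$.
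\end{proof}

\end{document}
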